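\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{blackbox}[thm]{Blackbox}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\newcommand{\nm}[1]{\lVert #1\rVert}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\tu}{\tilde u}
\newcommand{\G}{\mathbf G}
\newcommand{\kk}{\mathfrak k}

\begin{document}
\title{Travelling envelopes, an h-principle on manifolds with boundary, and the negative direction of Onsager's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the negative direction of Onsager's conjecture on every compact Riemannian manifold of dimension at least two, with or without boundary: for each $\beta<\frac13$ there are $C^\beta$ solutions of the Euler equation with any given smooth positive energy. They come from an h-principle in which the boundary values can also be prescribed, and whose only obstruction is the momentum of Killing fields.
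\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Onsager's conjecture}

Let $(M,g)$ be a compact, connected, smooth Riemannian manifold of dimension $n\ge2$. Its boundary is smooth and may be empty, and $\nu$ is the outward unit normal. An ideal fluid in $M$ obeys the Euler equation
\begin{equation}\label{eq:euler}
\left\{\begin{array}{rl}
\partial_tV+\Div(V\otimes V)+\nabla p=0&\text{in }M,\\
\Div V=0&\text{in }M,\\
\ip{V,\nu}=0&\text{on }\partial M.
\end{array}\right.
\end{equation}
Onsager \cite{On} predicted that weak solutions conserve the energy $\nm{V(t)}_{L^2}^2$ when their H\"older exponent is above $\frac13$ (the positive direction), and need not do so when it is below $\frac13$ (the negative direction).

The positive direction is now known in all of these geometries. It was proved on flat spaces without boundary in \cite{Ey,CET,CCFS}, on Euclidean domains in \cite{BT}, and on closed manifolds by Isett and Oh \cite{IO1}. Huynh \cite{H1,H2} treated manifolds with boundary. His theorem in \cite{H1} covers $L^3_tB^{1/3}_{3,1}$, and hence every H\"older exponent above $\frac13$.

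The work on the negative direction concerns flat metrics. Following De Lellis and Sz\'ekelyhidi \cite{DLS}, Isett \cite{I2} settled it on $\mathbb T^3$; see \cite{BDSV} for prescribed energy and an h-principle, and \cite{NV} for another proof. Giri and Radu \cite{GR} settled it on $\mathbb T^2$, where Du, Li and Ye \cite{DLY} later prescribed the energy. Compactly supported solutions in $\mathbb R^3$ were obtained below the exponent $\frac15$ by Isett and Oh \cite{IO2}, and below $\frac13$ by Enciso, Pe\~nafiel-Tom\'as and Peralta-Salas \cite{EPP}. For a general metric we know of no earlier construction of a non-conservative H\"older solution, with any exponent. We prove the following.

\begin{thm}[Onsager's conjecture, negative direction]\label{thm:onsager}
Let $0<\beta<\frac13$, and let $e:[0,T]\to(0,\infty)$ be smooth. Then \eqref{eq:euler} has a weak solution with $V\in C^\beta([0,T]\times M)$ such that $V=0$ on $\partial M$ and $\nm{V(t)}_{L^2}^2=e(t)$ for all $t$.
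\end{thm}

Combined with \cite{H1}, this shows that the Onsager exponent is $\frac13$ on every such $M$. Neither curvature, nor topology, nor a no-slip wall changes it. Theorem \ref{thm:onsager} is the simplest case of an h-principle (Theorem \ref{thm:h}), which also has the following consequences for each $\beta<\frac13$.
\begin{itemize}
\item A smooth incompressible motion is a weak limit of $C^\beta$ solutions with the same boundary values if and only if it conserves the momenta of the Killing fields tangent to the boundary (Corollary \ref{cor:closure}).
\item Any two smooth velocity fields with the same momenta are joined by a $C^\beta$ solution in any given time (Corollary \ref{cor:join}).
\item Every ball in every Riemannian manifold of dimension at least two supports nonzero $C^\beta$ solutions (Corollary \ref{cor:ball}).
\item Near every smooth solution there are initial data with infinitely many $C^\beta$ solutions of strictly decreasing energy (Corollary \ref{cor:nonunique}).
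\end{itemize}
We do not treat the endpoint $\beta=\frac13$ or the local energy inequality.

\subsection{Modularity}

Section \ref{sec:onsager} contains the construction. It begins with the statements of the tools it needs, and these are proved independently in Sections \ref{sec:calc}--\ref{sec:div}. Section \ref{sec:results} derives Theorem \ref{thm:onsager} and the corollaries from the h-principle.

\subsection{Motivation behind the approach}

To remove a \textbf{Reynolds stress}, one writes it as a sum of rank-one tensors and cancels each of them by the average of a fast shear wave. The exponent $\frac13$ is reached by keeping waves of different directions apart. Giri and Radu do this by switching the waves on at different times. That leaves a stress which oscillates in time, and they absorb it by solving the linearized Euler equation. The solution involves the Leray projection, so in a domain it would spread all the way to the wall.

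Our switches are \textbf{travelling envelopes}, which oscillate in space as well as in time. The leftover stress can then be absorbed to any order by an explicit expansion that involves only differential operators. This expansion does not feel the boundary, and it sees the curvature only in lower-order terms.

There are two costs. First, the expansion uses up many material derivatives. We recover them by mollifying at an extremely fine scale. Second, it leaves a tiny remainder, which has to be written as the divergence of a symmetric tensor. We cannot expect to do this in small balls with uniform constants, because a ball can be very close to having Killing fields without having any. We therefore solve this equation globally, and store the result in a separate part of the stress for which only $C^1$ bounds are needed.

\subsection{Blackboxes}

No convex integration theorem is assumed. We borrow three classical results:
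\begin{enumerate}
\item solvability and regularity for the traction problem of linear elasticity (Blackbox \ref{bb:traction});
\item the Helmholtz decomposition of a smooth vector field on $M$ into a smooth gradient and a smooth divergence-free field tangent to $\partial M$ \cite{Sch};
\item Seeley's extension operator \cite{Se}, which extends smooth functions past the end of an interval by a series of rescaled reflections.
\end{enumerate}
The last two are used only in Section \ref{sec:results}.

\subsection{For the specialists}

\begin{itemize}
\item Separating directions by oscillations in time is due to Cheskidov and Luo \cite{CL} and, at Onsager regularity, to Giri and Radu \cite{GR}. From \cite{GR} we also take the idea of transporting the waves by the corrected velocity. Travelling waves appear in \cite{DLY}, in connection with the energy. What is new here is the nested family of envelopes in Subsection \ref{sub:sep}, which makes the correction local.
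\item The rank-one decomposition goes back to Nash \cite{Na}, and the iterated parametrix for the divergence to Isett \cite{I1}. Many material derivatives, and a local inverse divergence with a tiny nonlocal remainder, are used in \cite{BMNV,NV}. Our way of regaining derivatives (Fact \ref{f:reg}) and of handling the remainder is different.
\item Compactly supported solutions of the symmetric divergence equation on manifolds are known \cite{De,IMOT}. We include a short proof of the version we need.
\item The role of momentum in Corollary \ref{cor:closure} was found in $\mathbb R^3$, below the exponent $\frac15$, in \cite{IO2}. H\"older h-principles for strict subsolutions originate in \cite{DS}.
\end{itemize}

\section{Common notation}

\begin{itemize}
\item $A\lesssim B$ means $A\le CB$. The constant may depend on $M$, on the given subsolution, on $\beta$ and on the number of derivatives. It never depends on the step $q$ or on the large parameter $\lambda_0$.
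\item $I$ is a compact time interval. We regard $M$ as a domain in a closed Riemannian manifold $\widetilde M$. Vector fields are identified with $1$-forms.
\item The norms $C^k$ and $C^\beta$ are taken jointly in space and time, while $C^k(M)$ refers to space only.
\item $X\odot Y=X\otimes Y+Y\otimes X$. The divergence contracts the first index, and $f*f'$ stands for a linear combination of contractions of $f\otimes f'$.
\item $D_u=\partial_t+\nabla_u$ and $\mathcal L_uv=\partial_tv+\Div(u\odot v)$. If $\Div v=0$, then $\mathcal L_uv=D_uv+\nabla_vu+(\Div u)v$.
\item $M_{\ge s}=\{x\in M:\mathrm{dist}(x,\partial M)\ge s\}$, and $M_{<s}$ is its complement. A \textbf{defining function} $\sigma$ is smooth, positive inside $M$, and vanishes to exactly first order on $\partial M$. If $\partial M=\emptyset$, then $M_{\ge s}=M$ and $\sigma=1$.
\item $\kk$ is the finite-dimensional space of Killing fields on $M$, and $\kk_N$ consists of those tangent to $\partial M$. The \textbf{momenta} of $V$ are the numbers $\int_M\ip{V,X}$ with $X\in\kk_N$.
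\item $P_l$ is mollification at scale $l$ on $\mathbb R\times\widetilde M$: apply a fixed partition of unity, convolve the components in space and time in each chart, and sum. It enlarges supports by $O(l)$, is bounded on $C^1$, and satisfies $\nm{P_lf}_{C^j}\lesssim l^{-j}\nm f_{C^0}$ and $\nm{f-P_lf}_{C^0}\lesssim l\nm f_{C^1}$.
\end{itemize}

\section{Onsager's conjecture}\label{sec:onsager}

\subsection{Summary of preliminaries}

\begin{defn}
A \textbf{gauge} is a triple $(u,\kappa,\mu)$, where $u$ is a smooth time-dependent vector field on $\widetilde M$ and $\kappa,\mu\ge1$. Its \textbf{letters} are the operators $\kappa^{-1}\nabla$ and $\mu^{-1}D_u$. A \textbf{word} is a composition of letters. For a smooth tensor field $f$ we set
\[
\nm f_k=\max\{\sup|Wf|:\ W\text{ is a word of length at most }k\},
\]
with the supremum over the space-time set under consideration. Raising $\kappa$ or $\mu$ can only decrease these norms.
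\end{defn}

\begin{fact}[Calculus; Section \ref{sec:calc}]\label{f:calc}
Suppose $\nm u_k\lesssim\mu$.
\begin{enumerate}
\item $\nm{f*f'}_k\lesssim\nm f_k\nm{f'}_k$. If $\nm f_k\lesssim1$, and $\Phi$ is a fixed map which is smooth near a fixed compact set containing the graph of $f$, then $\nm{\Phi(t,x,f)}_k\lesssim1$.
\item Let $\kappa^{-1}\le l\le1$ and $1+\nm u_k\lesssim\mu l$. If $\nm f_{C^j}\lesssim Al^{-j}$ for $j\le k$, then $\nm f_k\lesssim A$.
\item $\nm{\partial_tf}_{k-1}+\nm{\nabla f}_{k-1}\lesssim(\mu+\kappa+\kappa\nm u_k)\nm f_k$.
\item If $\nm y_{k-1}\lesssim\mu/\kappa$, then the gauges $(u,\kappa,\mu)$ and $(u+y,\kappa,\mu)$ give equivalent norms of each order up to $k$.
\end{enumerate}
\end{fact}

\begin{fact}[Transport; Section \ref{sec:calc}]\label{f:transport}
Let $\mu\ge1/\tau$, and suppose $D_uf=B*f+F$ for $|t-t_0|<\tau$. Assume that
\[
\nm u_k+\nm{\nabla u}_k+\nm B_k\lesssim1/\tau,\qquad\nm F_k\lesssim A/\tau,\qquad|\nabla^jf(t_0)|\lesssim A\kappa^j\quad(j\le k).
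\]
Then $\nm f_k\lesssim A$ for $|t-t_0|<\tau$.
\end{fact}

The next fact gains $K$ derivatives, at the price of a factor $\Gamma$ in the frequencies.

\begin{fact}[Regularization; Section \ref{sec:calc}]\label{f:reg}
Let $\lambda$ be large, $1\le\Gamma\le\lambda^{1/2}\le\omega\le\lambda^2$ and $\Gamma^L\ge\lambda^{10K}$. Suppose $\nm u_L\le\Gamma$ and $\nm{\nabla u}_L\le\omega$ in the gauge $(u,\lambda,\omega)$. Put $P=P_{\lambda^{-10}}$ and $\tu=Pu$, and write $\nm\cdot^\sim$ for the norms of the gauge $(\tu,\Gamma\lambda,\Gamma\omega)$. Then for every $f$,
\[
\nm{f-Pf}_{L-1}\lesssim\lambda^{-8}\nm f_L,\qquad\nm{Pf}^\sim_{L+K}\lesssim\nm f_L,\qquad\nm{\nabla\tu}^\sim_{L+K}\lesssim\omega.
\]
\end{fact}

\begin{defn}
Fix a gauge with $\nm u_k+\nm{\nabla u}_k\lesssim\mu$, a number $\Gamma\ge1$, and a compact set $S$ in the interior of $I\times M$. A \textbf{phase} is a function $\phi=\mu't+\kappa'\psi$ defined near $S$, where $\mu'\ge0$, $\kappa'\ge\Gamma\kappa$, $D_u\psi=0$, and $\nm{\nabla\psi}_k\lesssim1\lesssim|\nabla\psi|$ on $S$.

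A \textbf{profile} of size $A$ and order $k$ is a smooth tensor field $F(t,x,\theta)$ which is supported in $S$, is $2\pi$-periodic with mean zero in $\theta$, and satisfies $\sup_\theta\nm{\partial_\theta^jF}_k\lesssim_jA$ for all $j$. We write $F[\phi]=F(t,x,\phi(t,x))$. Derivatives of a profile in $(t,x)$ are taken with $\theta$ frozen.
\end{defn}

The chain rule gives
\begin{equation}\label{eq:chain}
\nabla(F[\phi])=(\kappa'\nabla\psi\otimes\partial_\theta F+\nabla F)[\phi],\qquad D_u(F[\phi])=(\mu'\partial_\theta F+D_uF)[\phi].
\end{equation}
Hence $\nm{F[\phi]}_k\lesssim A$ in the gauge $(u,\kappa',\max(\mu,\mu'))$. This bound does not use the vanishing of the mean.

\begin{fact}[Profiles; Section \ref{sec:prof}]\label{f:prof}
Let $\phi$ be a phase, and let $F$ be a profile of size $A$ and order $k\ge2N\ge2$. All profiles below are supported in $\supp F$.
\begin{enumerate}
\item If $F$ is a vector orthogonal to $\nabla\psi$, there is a profile $F^\circ$ of size $A\kappa/\kappa'$ and order $k-1$ such that $(F+F^\circ)[\phi]$ is divergence-free.
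\item If $F$ is a vector, there are profiles $\Sigma$ (symmetric) and $r$, of sizes $A/\kappa'$ and $\Gamma^{-N}A$ and of order $k-N$, such that $F[\phi]=\Div(\Sigma[\phi])+r[\phi]$.
\item If $F$ is a scalar, then $|\int_MF[\phi]|\lesssim\Gamma^{-N}A$ and $|\frac d{dt}\int_MF[\phi]|\lesssim(\mu+\mu')\Gamma^{-N}A$.
\item If $F$ is a vector and $\mu'\ge\Gamma\mu$, there are profiles $X,\Pi,r$, of sizes $A/\mu'$, $A/\kappa'$, $\Gamma^{-N}A$ and of order $k-2N$, such that
\[
\Div(X[\phi])=0,\qquad\mathcal L_u(X[\phi])+\nabla(\Pi[\phi])+F[\phi]=r[\phi].
\]
\end{enumerate}
\end{fact}

\begin{fact}[Symmetric divergence; Section \ref{sec:div}]\label{f:div}
There are $s_0>0$, $k_0\in\mathbb N$ and a linear map $\mathcal R$, from the smooth vector fields on $M$ that are $L^2$-orthogonal to $\kk$ to the smooth symmetric $2$-tensors, such that
\[
\Div\mathcal RF=F,\qquad\mathcal RF=0\text{ on }\partial M,\qquad\nm{\mathcal RF}_{C^k(M)}\lesssim\nm F_{C^{k+k_0}(M)}.
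\]
If $0<s\le s_0$ and $\supp F\subset M_{\ge s}$, then $\supp\mathcal RF\subset M_{\ge s}$.
\end{fact}

\subsection{Formulation of the h-principle}

\begin{defn}
A continuous pair $(V,p)$ on $I\times M$ is a \textbf{weak solution} of \eqref{eq:euler} if $\int_M\ip{V(t),\nabla f}=0$ for all $t\in I$ and $f\in C^\infty(M)$, and
\[
\iint_{I\times M}\ip{V,\partial_tX}+\ip{V\otimes V,\nabla X}+p\Div X=0
\]
for every smooth $X$ which is tangent to $\partial M$ and vanishes near the ends of $I$.
\end{defn}

The test fields need not vanish on $\partial M$, so these are Hodge weak solutions in the language of \cite{H1}. Testing with elements of $\kk_N$ shows that their momenta are constant.

\begin{defn}
A \textbf{strict subsolution} is a smooth solution $(\bar V,\bar p,\bar R)$ on $I\times M$ of
\begin{equation}\label{eq:ER}
\partial_tu+\Div(u\otimes u+R)+\nabla p=0,\qquad\Div u=0,\qquad\ip{u,\nu}=0\text{ on }\partial M,
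\end{equation}
whose stress has the form $\bar R=\eta(t)\sigma(x)h(t,x)$. Here $\eta\ge0$ is smooth and vanishes at the ends of $I$, $\sigma$ is a defining function, and $h$ is smooth, symmetric and positive definite on all of $I\times M$.
\end{defn}

\begin{thm}[h-principle]\label{thm:h}
Let $(\bar V,\bar p,\bar R)$ be a strict subsolution and $0<\beta<\frac13$. There is a sequence of weak solutions $(V_j,p_j)\in C^\beta(I\times M)\times C^{2\beta}(I\times M)$ with the following properties.
\begin{enumerate}
\item $(V_j,p_j)=(\bar V,\bar p)$ wherever $\eta\sigma=0$, and in particular on $\partial M$ and at the ends of $I$.
\item $\int_M|V_j|^2=\int_M(|\bar V|^2+\tr\bar R)$ at every time.
\item The $V_j$ are uniformly bounded. Moreover $V_j\rightharpoonup\bar V$ and $V_j\otimes V_j\rightharpoonup\bar V\otimes\bar V+\bar R$ weak-$*$ in $L^\infty(M)$, uniformly in $t$.
\end{enumerate}
\end{thm}

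\subsection{The iteration}

We begin with the choices that are made once and for all.

\paragraph{Normalizations.} Extend $\bar V$ to a smooth compactly supported field on $\mathbb R\times\widetilde M$, and extend $h$ to a neighbourhood of $I\times M$. No equation is imposed outside $I\times M$.

For a vector field $y$ let $\mathfrak m(y)\in\kk^*$ be the functional $X\mapsto\int_M\ip{y,X}$. Among the divergence-free fields with compact support in the interior of $M$, choose finitely many $Z_i$ such that the $\mathfrak m(Z_i)$ are a basis for the image of all such fields. Choose a smooth function $\chi_*$, also supported in the interior, with $n\int_M\chi_*=1$. Decrease $s_0$ so that $\chi_*$ and the $Z_i$ are supported in $M_{\ge s_0}$.

Two defining functions differ by a smooth positive factor, which can be absorbed in $h$. So we may assume that $\eta\le1$, and that $\sigma$ is a nondecreasing function of $\mathrm{dist}(x,\partial M)$ which equals $1$ on $M_{\ge s_0}$. Put $\varrho=\eta\sigma$, and extend it by zero to a Lipschitz function. For $c>0$, each nonempty time slice of $\{\varrho\ge c\}$ has the form $M_{\ge s}$ with $0<s\le s_0$. Therefore $\mathcal R$, applied at each time, preserves support in $\{\varrho\ge c\}$.

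\paragraph{Patches.} At a point, choose $n(n+1)/2$ vectors $e_i$ such that the $e_i\otimes e_i$ are a basis of the symmetric tensors. After a linear change of these vectors, $\sum e_i\otimes e_i=h$ at that point. Since $n\ge2$, each $e_i$ is annihilated by a nonzero covector. Extend these vectors and covectors as constants in a chart.

By compactness we obtain finitely many open sets $O_\alpha$ covering $I\times M$, together with smooth vector fields $e_{\alpha i}$ and functions $\psi^0_{\alpha i}$ on $\widetilde M$, such that on $\overline{O_\alpha}$:
\begin{itemize}
\item the $e_{\alpha i}\otimes e_{\alpha i}$ are a basis in which $h$ has positive coefficients;
\item $\nabla\psi^0_{\alpha i}$ is nonzero and orthogonal to $e_{\alpha i}$.
\end{itemize}
Choose $\chi_\alpha\in C_c^\infty(O_\alpha)$ with $\sum\chi_\alpha^2=1$ on $I\times M$, and $\vartheta\in C_c^\infty(-1,1)$ with $\sum_{k\in\mathbb Z}\vartheta(t-k)^2=1$. Choose also $\hat\chi_\alpha\in C_c^\infty(O_\alpha)$ and $\hat\vartheta\in C_c^\infty(-1,1)$, with values in $[0,1]$ and equal to $1$ near $\supp\chi_\alpha$ and $\supp\vartheta$ respectively.

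A \textbf{colour} is a triple $c=(\alpha,i,\pm)$, where $\pm$ is a parity. We number the colours $1,\dots,m$.

\paragraph{Parameters.} Choose in this order $\epsilon>0$ and integers $N,K,L$ with
\[
(2m+8)\epsilon\le1-3\beta,\qquad N\epsilon^2\ge2k_0+20,\qquad K=3N+5,\qquad L\epsilon^2\ge10K.
\]
The large number $\lambda_0$ is chosen last. For $q\ge0$ set
\[
\lambda_{q+1}=\lambda_q^{1+\epsilon},\qquad\Gamma_q=\lambda_q^{\epsilon^2},\qquad\delta_q=(\lambda_1/\lambda_{q+1})^{2\beta},\qquad\omega_q=\lambda_q(\lambda_1/\lambda_q)^\beta.
\]
Let $\chi:\mathbb R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,2]$ and to $1$ on $[3,\infty)$, and define
\[
\rho_q=\varrho+(\delta_q-\varrho)\chi(\varrho/\delta_q)^2.
\]
Then $\min(\varrho,\delta_q)\le\rho_q\le3\delta_q$. Since $\delta_0=1$, we have $\rho_0=\varrho$.

\begin{defn}
A \textbf{state of level $q$} is a smooth solution $(u,p,R)$ of \eqref{eq:ER} with a splitting $R=\rho_qh+E+J$ into symmetric tensors, such that:
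\begin{enumerate}
\item[(a)] $u-\bar V$, $p-\bar p$, $E$ and $J$ are supported in $\{\varrho\ge\delta_q\}$ (we extend them by zero);
\item[(b)] in the gauge $(u,\lambda_q,\omega_q)$ we have $\nm u_L\le\Gamma_q$, $\nm{\nabla u}_L\le\omega_q$ and $\nm E_L\le\delta_q/\Gamma_q$;
\item[(c)] $\nm J_{C^0}\le\delta_q/\Gamma_q$ and $\nm J_{C^1}\le\Gamma_q$;
\item[(d)] $\int_M(|u|^2+\tr R)=\int_M(|\bar V|^2+\tr\bar R)$ at every time.
\end{enumerate}
\end{defn}

\begin{prop}[One step]\label{prop:step}
If $\lambda_0$ is large enough, then for each state $(u,p,R)$ of any level $q$ there is a state $(u_+,p_+,R_+)$ of level $q+1$ with
\begin{equation}\label{eq:incr}
\nm{u_+-u}_{C^j}\lesssim\delta_q^{1/2}\lambda_{q+1}^j,\qquad\nm{p_+-p}_{C^j}\lesssim\delta_q\lambda_{q+1}^j\qquad(j=0,1).
\end{equation}
Moreover, for smooth test fields $\varphi,\Phi$ on $M$, and uniformly in $t$,
\begin{equation}\label{eq:weak}
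\Big|\int_M\ip{u_+-u,\varphi}\Big|+\Big|\int_M\ip{u_+\otimes u_++R_+-u\otimes u-R,\Phi}\Big|\lesssim_{\varphi,\Phi}\lambda_q^{-2}.
\end{equation}
\end{prop}

We first show that the proposition is enough.

\begin{proof}[Proof of Theorem \ref{thm:h}]
Since $\beta<\frac13$ is arbitrary, it suffices to obtain every exponent $\beta'<\beta$. For large $\lambda_0$ the subsolution is a state of level $0$, with $E=J=0$. The proposition gives states $(u_q,p_q,R_q)$ of all levels. Interpolation in \eqref{eq:incr} yields
\[
\nm{u_{q+1}-u_q}_{C^{\beta'}}\lesssim\lambda_1^\beta\lambda_{q+1}^{\beta'-\beta},\qquad\nm{p_{q+1}-p_q}_{C^{2\beta'}}\lesssim\lambda_1^{2\beta}\lambda_{q+1}^{2\beta'-2\beta}.
\]
So $(u_q,p_q)$ converges in $C^{\beta'}\times C^{2\beta'}$ to a pair $(V,p)$. The stresses vanish on $\partial M$ and satisfy $\nm{R_q}_{C^0}\lesssim\delta_q\to0$, so $(V,p)$ is a weak solution.

Properties 1 and 2 follow from (a) and (d). Also $\nm{V-\bar V}_{C^0}\lesssim\sum_q\delta_q^{1/2}\lesssim1$, independently of $\lambda_0$. Summing \eqref{eq:weak} over $q$ and letting $\lambda_0\to\infty$ gives property 3.
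\end{proof}

The rest of this section proves Proposition \ref{prop:step}.

\subsection{Splitting the stress}

We drop the index $q$ and write $+$ for $q+1$. Put $\Lambda=\lambda_+/\lambda=\Gamma^{1/\epsilon}$. Then
\begin{gather*}
\omega=\Lambda^\beta\delta^{1/2}\lambda,\qquad\omega_+=\delta^{1/2}\lambda_+,\qquad\delta_+=(\Lambda\Gamma)^{-2\beta}\delta,\\
\Lambda^{1-3\beta}\ge\Gamma^{2m+8},\qquad\min(\lambda,\omega)\,\delta_+\ge\Gamma^4.
\end{gather*}
The last inequality follows from $\omega\ge\lambda^{1-\beta}$, $\delta_+\ge\lambda^{-2\beta(1+\epsilon)^2}$ and $8\epsilon\le1-3\beta$. Define
\begin{gather*}
\kappa_j=\Gamma^{j+1}\lambda\quad(0\le j\le m),\qquad\mu_0=\Gamma\omega,\qquad\mu_j=\Gamma^{j+m+4}\omega\quad(1\le j\le m),\\
\tau=1/\mu_0,\qquad\kappa_w=\lambda_+/\Gamma,\qquad l=\Gamma^{-3}\delta_+,\qquad U=\Gamma^{-m-3}\delta\lambda/\omega.
\end{gather*}
Thus $U=\delta\kappa_j/\mu_j$ for every $j\ge1$. Substitution gives
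\begin{equation}\label{eq:order}
\Gamma\kappa_m\le\kappa_w,\qquad\Gamma\mu_m\le\omega_+\le\lambda_+,\qquad U\le\delta^{1/2}\le\mu_m/\kappa_m,\qquad\kappa_mU\le\omega.
\end{equation}
The three main errors will have the sizes
\[
U^2=\Gamma^{-2m-6}\Lambda^{-2\beta}\delta,\qquad\delta\tau\kappa_mU=\Gamma^{-3}\Lambda^{-2\beta}\delta,\qquad\delta^{1/2}\mu_m/\kappa_w=\Gamma^{2m+5}\Lambda^{\beta-1}\delta.
\]
Since $\delta_+\ge\Gamma^{-1}\Lambda^{-2\beta}\delta$ and $\Lambda^{1-3\beta}\ge\Gamma^{2m+8}$,
\begin{equation}\label{eq:errors}
U^2+\delta\tau\kappa_mU+\delta^{1/2}\mu_m/\kappa_w\lesssim\Gamma^{-2}\delta_+.
\end{equation}
In every gauge below the velocity has norm $O(\Gamma)$, and both frequencies are at most $\lambda_+$. So Fact \ref{f:calc}(3) gives the crude bound
\begin{equation}\label{eq:crude}
\nm f_{C^k}\lesssim\lambda^{2k}\nm f_k.
\end{equation}

Let $\tu=Pu$ and $\tilde E=PE$ as in Fact \ref{f:reg}, and let $\tilde J=P_lJ$. Write $\G_j$ for the gauge $(\tu,\kappa_j,\mu_j)$. By Fact \ref{f:reg}, and by Fact \ref{f:calc}(2) for $\tilde J$, we have in $\G_0$ and to order $L+K$
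\[
\nm\tu\lesssim\Gamma,\qquad\nm{\nabla\tu}\lesssim\omega,\qquad\nm{\tilde E}+\nm{\tilde J}\lesssim\delta/\Gamma.
\]
Both $\tilde E$ and $\tilde J$ are supported in $\{\varrho\ge\delta/2\}$.

\begin{rem}
We will lose $2N+1$ orders in Subsection \ref{sub:sep}, and $N+3$ in Subsection \ref{sub:waves}. Since $K=3N+5$, all the estimates there hold to order at least $L+1$. We omit the order from the notation.
\end{rem}

The stress to be removed is
\[
Q=(\rho-\rho_+)h+\tilde E+\tilde J.
\]
Since $\rho=\varrho$ where $\varrho\le3\delta_+$, we have $\rho-\rho_+=a^2$ with $a=\chi(\varrho/\delta_+)(\rho-\delta_+)^{1/2}$. On $\supp a\subset\{\varrho\ge2\delta_+\}$ we have $\rho-\delta_+\ge\delta_+$, and the $j$-th derivatives of $\rho$ are $O(\delta_+^{1-j})$ for $j\ge1$. Hence $\nm a_{C^j}\lesssim\delta^{1/2}\delta_+^{-j}$, and Fact \ref{f:calc}(2) gives $\nm a\lesssim\delta^{1/2}$ in $\G_0$. On $\{\varrho\ge\delta/2\}$ we have $a^2\ge\delta/4$. Therefore
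\[
Q=a^2\hat h,\qquad\text{where }\hat h=h+a^{-2}(\tilde E+\tilde J)\text{ and }\nm{\hat h-h}\lesssim1/\Gamma\text{ in }\G_0.
\]

For a colour $c=(\alpha,i,\pm)$, let $k$ run over the integers of parity $\pm$. The intervals $|t-k\tau|<\tau$ are then disjoint. Put
\[
\chi_c=\chi_\alpha\sum_k\vartheta(t/\tau-k),\qquad\hat\chi_c=\hat\chi_\alpha\sum_k\hat\vartheta(t/\tau-k).
\]
On each of these intervals define $\psi_c$ by
\begin{equation}\label{eq:phase}
D_{\tu}\psi_c=0,\qquad\psi_c(k\tau,\cdot)=\psi^0_{\alpha i}.
\end{equation}
Then $D_{\tu}\nabla\psi_c=\nabla\tu*\nabla\psi_c$, so Fact \ref{f:transport} gives $\nm{\nabla\psi_c}\lesssim1$ in $\G_0$. Integration along trajectories gives $|\nabla\psi_c-\nabla\psi^0_{\alpha i}|\lesssim\tau\omega=1/\Gamma$. In particular $|\nabla\psi_c|\gtrsim1$ on $\supp\hat\chi_c$.

On that set let $\xi_c$ be the component of $e_{\alpha i}$ orthogonal to $\nabla\psi_c$. Then $|\xi_c-e_{\alpha i}|\lesssim1/\Gamma$. So, for a fixed $\alpha$ and parity, the tensors $\xi_c\otimes\xi_c$ are still a basis. In this basis $\hat h$ has coefficients $\gamma_c\gtrsim1$, which are smooth functions of $\hat h$ and the $\xi_c$. With $a_c=a\chi_c\gamma_c^{1/2}$ we obtain
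\begin{equation}\label{eq:split}
Q=\sum_{c=1}^mQ_c,\qquad Q_c=a_c^2\,\xi_c\otimes\xi_c,\qquad\nm{a_c}\lesssim\delta^{1/2},\quad\nm{\xi_c}\lesssim1\quad\text{in }\G_0.
\end{equation}

\subsection{Separating the directions}\label{sub:sep}

Fix smooth $2\pi$-periodic functions $\mathsf f$ and $\mathsf k$ such that $\mathsf f^2$ has mean $1$, $0\le\mathsf k\le1$, $\mathsf k\not\equiv1$, and $\mathsf k=1$ near $\supp\mathsf f$. Define
\[
\phi_c=\mu_ct+\kappa_c\psi_c,\qquad
\mathsf H_c(t,x,\theta)=\frac{1-\hat\chi_c\,\mathsf k(\theta)}{\big(\frac1{2\pi}\int_0^{2\pi}(1-\hat\chi_c\,\mathsf k)^2\,d\theta\big)^{1/2}},\qquad H_c=\mathsf H_c[\phi_c],
\]
with $H_c=1$ off $\supp\hat\chi_c$. The denominator is bounded below, and $\mathsf H_c^2$ has mean $1$ in $\theta$. By \eqref{eq:chain}, $\nm{H_c}\lesssim1$ in $\G_c$. The new amplitudes are
\[
b_c=a_c\,\mathsf f(\phi_c)\prod_{j<c}H_j,\qquad\nm{b_c}\lesssim\delta^{1/2}\text{ in }\G_m.
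\]

\begin{lem}[Separation]\label{lem:sep}
The $b_c$ have pairwise disjoint supports. There are a divergence-free field $v$, a function $\pi$ and a field $r_1$, all supported in $\supp a$, such that
\begin{equation}\label{eq:newton}
\mathcal L_{\tu}v+\nabla\pi+\Div\Big(\sum_cb_c^2\,\xi_c\otimes\xi_c-Q\Big)=r_1.
\end{equation}
In $\G_m$ they satisfy $\nm v\lesssim U$, $\nm\pi\lesssim\delta$ and $\nm{r_1}\lesssim\Gamma^{-N}\delta\kappa_m$.
\end{lem}

\begin{proof}
Near $\supp b_j$ we have $\hat\chi_j=1$ and $\mathsf k(\phi_j)=1$. So $H_j$ vanishes there, and hence so does $b_c$ for every $c>j$. This proves disjointness.

Next we use the telescoping identity
\[
\mathsf f(\phi_c)^2\prod_{i<c}H_i^2-1=(\mathsf f(\phi_c)^2-1)\prod_{i<c}H_i^2+\sum_{j<c}(H_j^2-1)\prod_{i<j}H_i^2.
\]
Multiplying by $Q_c$ and summing over $c$, we find
\begin{equation}\label{eq:tele}
\sum_cb_c^2\,\xi_c\otimes\xi_c-Q=\sum_{j=1}^mB_j[\phi_j],\qquad
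B_j=\Big((\mathsf f(\theta)^2-1)Q_j+(\mathsf H_j^2-1)\sum_{c>j}Q_c\Big)\prod_{i<j}H_i^2.
\end{equation}
The tensor $B_j$ has mean zero in $\theta$, and its coefficients involve only the phases $\phi_i$ with $i<j$. It is therefore a profile of size $\delta$ in the gauge $\G_{j-1}$, supported in $\supp\hat\chi_j\cap\supp a$. On this set $\phi_j$ is a phase for that gauge, with $\kappa_j\ge\Gamma\kappa_{j-1}$ and $\mu_j\ge\Gamma\mu_{j-1}$.

By \eqref{eq:chain}, $\Div(B_j[\phi_j])=F_j[\phi_j]$ for a profile $F_j$ of size $\delta\kappa_j$. Fact \ref{f:prof}(4) gives profiles $X_j$ and $\Pi_j$ of sizes $\delta\kappa_j/\mu_j=U$ and $\delta$, and a remainder of size $\Gamma^{-N}\delta\kappa_j$. Take $v=\sum X_j[\phi_j]$ and $\pi=\sum\Pi_j[\phi_j]$, and let $r_1$ be the sum of the evaluated remainders.
\end{proof}

\subsection{Adding the waves}\label{sub:waves}

Put $u'=\tu+v$. By \eqref{eq:order} and Fact \ref{f:calc}(4), the gauge $\G'=(u',\kappa_m,\mu_m)$ is equivalent to $\G_m$, and in it $\nm{\nabla u'}\lesssim\omega$. We also set $\G''=(u',\kappa_w,\mu_m)$.

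Define $\psi_c'$ as in \eqref{eq:phase}, with $u'$ in place of $\tu$. The difference $\Delta_c=\nabla\psi'_c-\nabla\psi_c$ vanishes at $t=k\tau$ and satisfies
\[
D_{u'}\Delta_c=\nabla u'*\Delta_c+\nabla v*\nabla\psi_c-\nabla_v\nabla\psi_c.
\]
Fact \ref{f:transport} gives $\nm{\Delta_c}\lesssim\tau\kappa_mU\le1/\Gamma$ in $\G'$. Hence $\phi'_c=\kappa_w\psi'_c$ is a phase for $\G'$ on $\supp b_c$. The component $\xi_c'$ of $e_{\alpha i}$ orthogonal to $\nabla\psi'_c$ satisfies
\begin{equation}\label{eq:flow}
\nm{\xi'_c-\xi_c}\lesssim\tau\kappa_mU\quad\text{in }\G'.
\end{equation}

Apply Fact \ref{f:prof}(1) to $\sqrt2\,b_c\xi'_c\cos\theta$. We get profiles
\[
W_c=\sqrt2\,b_c\xi'_c\cos\theta+W_c^\circ,\qquad W_c^\circ\text{ of size }\delta^{1/2}\kappa_m/\kappa_w,
\]
such that each $W_c[\phi'_c]$ is divergence-free. Let $w=\sum_cW_c[\phi'_c]$, so that $\nm w\lesssim\delta^{1/2}$ in $\G''$. The summands have disjoint supports. Therefore
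\begin{equation}\label{eq:ww}
w\otimes w=\sum_cb_c^2\,\xi_c\otimes\xi_c+\sum_cC_c[\phi'_c]+\Sigma_0,\qquad C_c=b_c^2\cos(2\theta)\,\xi'_c\otimes\xi'_c,
\end{equation}
where $\Sigma_0$ collects the terms containing $W_c^\circ$ or $\xi'_c-\xi_c$. By \eqref{eq:flow}, \eqref{eq:order} and \eqref{eq:errors},
\[
\nm{\Sigma_0}\lesssim\delta\kappa_m/\kappa_w+\delta\tau\kappa_mU\lesssim\Gamma^{-2}\delta_+\quad\text{in }\G''.
\]

We have $D_{u'}\phi'_c=0$ and $\xi'_c\perp\nabla\phi'_c$. So no derivative falls on the phase in
\[
\mathcal L_{u'}(W_c[\phi'_c])+\Div(C_c[\phi'_c])=\big(D_{u'}W_c+\nabla_{W_c}u'+(\Div u')W_c+\Div C_c\big)[\phi'_c].
\]
The profile on the right has size $\delta^{1/2}\mu_m+\delta\kappa_m\lesssim\delta^{1/2}\mu_m$. Apply Fact \ref{f:prof}(2) to it, sum over $c$, and use \eqref{eq:ww}. The result is
\begin{equation}\label{eq:nash}
\mathcal L_{u'}w+\Div\Big(w\otimes w-\sum_cb_c^2\,\xi_c\otimes\xi_c-\Sigma_0-\Sigma_1\Big)=r_2.
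\end{equation}
Here $\Sigma_1$ is a sum of symmetric profiles evaluated at the $\phi_c'$, and in $\G''$
\[
\nm{\Sigma_1}\lesssim\delta^{1/2}\mu_m/\kappa_w\lesssim\Gamma^{-2}\delta_+,\qquad\nm{r_2}\lesssim\Gamma^{-N}\delta^{1/2}\mu_m.
\]

Put $y=v+w$ and $r=r_1+r_2$. Adding \eqref{eq:newton} and \eqref{eq:nash} gives
\begin{equation}\label{eq:y}
\partial_ty+\Div Y+\nabla\pi=r,\qquad Y=\tu\odot v+u'\odot w+w\otimes w-Q-\Sigma_0-\Sigma_1.
\end{equation}
All of $y,Y,\pi,r$ are supported in $\supp a$. By the choice of $N$,
\begin{equation}\label{eq:r}
\nm r\lesssim\lambda^{-2k_0-18}\quad\text{in }\G''.
\end{equation}

By \eqref{eq:tele} and \eqref{eq:ww},
\[
Y=\sum_j(\tu\odot X_j+B_j)[\phi_j]+\sum_c(u'\odot W_c+C_c)[\phi'_c]-\Sigma_1.
\]
Thus $Y$, like $y$, is a sum of evaluated profiles of size $O(\Gamma)$. For fixed smooth $\varphi$ and $\Phi$, Fact \ref{f:prof}(3) therefore gives
\begin{equation}\label{eq:osc}
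\Big\|\int_M\ip{y,\varphi}\Big\|_{C^1(I)}+\Big\|\int_M\ip{Y,\Phi}\Big\|_{C^1(I)}\lesssim_{\varphi,\Phi}\Gamma^{1-N}\mu_m\le\lambda^{-14}.
\end{equation}

\subsection{Closing the iteration}

\paragraph{Momentum.} Let $z=\sum_iz_i(t)Z_i$ be determined by $\mathfrak m(z)=-\mathfrak m(y)$. Killing fields are divergence-free and have antisymmetric gradient. So pairing \eqref{eq:y} with them gives $\frac d{dt}\mathfrak m(y)=\mathfrak m(r)$. It follows that $r+\partial_tz$ is orthogonal to $\kk$.

For a scalar $f$ supported in the interior, $\frac d{dt}\int_Mf=\int_M(D_{u'}f+f\Div u')$. Iterate this with $f=\ip{r,X}$ for $X\in\kk$, and recall that $z$ vanishes at the ends of $I$. By \eqref{eq:r} we get
\[
|z_i^{(j)}|\lesssim\mu_m^j\lambda^{-2k_0-18}\qquad(0\le j\le L+1).
\]
Consequently $\nm z_L+\nm{\nabla z}_L\lesssim\lambda^{-18}$ in $\G''$. By \eqref{eq:crude} we also have $\nm{r+\partial_tz}_{C^{k_0+1}}\lesssim\lambda^{-14}$. Fact \ref{f:div} now gives
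\[
\Sigma_2=\mathcal R(r+\partial_tz),\qquad\nm{\Sigma_2}_{C^1}\lesssim\lambda^{-14}.
\]

\paragraph{Energy.} Let $\mathcal E(t)=\int_M\tr(Y-\Sigma_2)$. By \eqref{eq:osc}, $\nm{\mathcal E}_{C^1}\lesssim\lambda^{-14}$.

\paragraph{The new state.} Set $u_+=u+y+z$ and $p_+=p+\pi+\mathcal E\chi_*$, and define $R_+$ by
\begin{equation}\label{eq:new}
u_+\otimes u_++R_+=u\otimes u+R+Y-\Sigma_2-\mathcal E\chi_*g.
\end{equation}
Equation \eqref{eq:ER} for the new triple follows from \eqref{eq:y}. Taking the trace in \eqref{eq:new} and integrating gives (d). Estimate \eqref{eq:weak} follows from \eqref{eq:osc} and the bounds for $z$, $\Sigma_2$ and $\mathcal E$.

In $\G''$ we have $\nm{y+z}\lesssim\delta^{1/2}$ and $\nm\pi\lesssim\delta$. Since $\mu_m+\Gamma\kappa_w\lesssim\lambda_+$, Fact \ref{f:calc}(3) gives \eqref{eq:incr}.

Expanding \eqref{eq:new}, we find $R_+=\rho_+h+E_++J_+$ with
\begin{align*}
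E_+&=-\Sigma_0-\Sigma_1-v\otimes v,\\
J_+&=(J-\tilde J)+\big[(E-\tilde E)-(u-\tu)\odot y-(u+y)\odot z-z\otimes z-\Sigma_2-\mathcal E\chi_*g\big].
\end{align*}
It remains to check (a), (b) and (c) at level $q+1$.

\paragraph{(a)} The terms $z$ and $\mathcal E\chi_*$ are supported in $\{\eta\ge2\delta_+\}\times M_{\ge s_0}$, where $\varrho\ge2\delta_+$. The operator $\mathcal R$ preserves support in $\{\varrho\ge\delta_+\}$. Every other new term is supported in $\supp a$ or in $\{\varrho\ge\delta/2\}$.

\paragraph{(b)} Consider the gauges with frequencies $(\lambda_+,\omega_+)$ and velocities $u,\tu,u',u_+$. The successive differences of these velocities are $\tu-u$, $v$ and $w+z+(u-\tu)$. To order $L-1$, each has norm $O(\delta^{1/2})=O(\omega_+/\lambda_+)$ in the preceding gauge. By Fact \ref{f:calc}(4), all four gauges are equivalent up to order $L$. So in $(u_+,\lambda_+,\omega_+)$, using \eqref{eq:order} and \eqref{eq:errors},
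\[
\nm{u_+}_L\lesssim\Gamma,\qquad\nm{\nabla u_+}_L\lesssim\omega+\kappa_w\delta^{1/2}\lesssim\omega_+/\Gamma,\qquad\nm{E_+}_L\lesssim\Gamma^{-2}\delta_+.
\]

\paragraph{(c)} By Fact \ref{f:reg}, \eqref{eq:crude} and the bounds above, the bracket in $J_+$ is $O(\lambda^{-2})$ in $C^1$. Hence
\[
\nm{J_+}_{C^0}\lesssim l\Gamma+\lambda^{-2}\lesssim\Gamma^{-2}\delta_+,\qquad\nm{J_+}_{C^1}\lesssim\Gamma.
\]

Since $\Gamma_+=\Gamma^{1+\epsilon}$ with $0<\epsilon<1$, each bound in (b) and (c) is better than required by a fixed positive power of $\lambda$. This absorbs the constants once $\lambda_0$ is large, uniformly in $q$. Proposition \ref{prop:step} is proved. \qed

\section{Calculus along a flow}\label{sec:calc}

\begin{proof}[Proof of Fact \ref{f:calc}]
The product estimate is the Leibniz rule. For (2), write
\[
\kappa^{-1}\nabla f=(\kappa l)^{-1}\,l\nabla f,\qquad\mu^{-1}D_uf=(\mu l)^{-1}(l\partial_tf+u*l\nabla f).
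\]
The fields $l\nabla f$ and $l\partial_tf$ satisfy the hypothesis with $k-1$ in place of $k$, so (2) follows by induction. Taking $l=1$ shows that fixed smooth tensors have bounded norms. The composition estimate in (1) then follows from the chain rule. Item (3) follows from $\partial_t=D_u-\nabla_u$.

For (4), use
\[
\mu^{-1}D_{u+y}f=\mu^{-1}D_uf+(\kappa y/\mu)*\kappa^{-1}\nabla f.
\]
Thus a letter of the new gauge, applied to $f$, gives a field whose old norm of order $k-1$ is $O(\nm f_k)$. By induction the same is true of its new norm of order $k-1$. This gives one inequality. In particular $y$ satisfies its hypothesis in the new gauge too, and exchanging the two gauges gives the other inequality.
\end{proof}

\begin{rem}
The proof of (4) is pointwise: it compares the values of words at a single point.
\end{rem}

\begin{proof}[Proof of Fact \ref{f:transport}]
We have $[D_u,\nabla]f=\nabla u*\nabla f+\mathrm{Rm}*u*f$, where $\mathrm{Rm}$ is the curvature tensor. So for $j\le k$ the fields $f_j=(\kappa^{-1}\nabla)^jf$ satisfy
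\[
D_uf_j=\sum_{i\le j}B_{ji}*f_i+(\kappa^{-1}\nabla)^jF,\qquad\nm{B_{ji}}_{k-j}\lesssim1/\tau.
\]
Gronwall's inequality along the trajectories of $u$ gives $|f_j|\lesssim A$. A letter applied to $f_j$ produces either $f_{j+1}$ or $\mu^{-1}$ times the right side above. Since $\mu\tau\ge1$, induction on $i$ gives $\nm{f_j}_i\lesssim A$ whenever $i+j\le k$.
\end{proof}

\begin{proof}[Proof of Fact \ref{f:reg}]
Let $\ell=\lambda^{-10}$, and let $\partial$ denote any first derivative in space or time. By Fact \ref{f:calc}(3), $\nm{\partial f}_{k-1}\lesssim\lambda^2\nm f_k$ for $k\le L$.

\emph{Translations are bounded.} Work on a compact part of a chart. The coordinate frames are fixed smooth tensors. So, up to order $L$, we get equivalent norms by letting $\lambda^{-1}\partial_i$ and $\omega^{-1}(\partial_t+u^i\partial_i)$ act on components. Write $|f|_k$ for the pointwise version of this norm. For $\mathbf a\in\mathbb R^{1+n}$ with $|\mathbf a|\le\ell$, let $f^{\mathbf a}=f(\cdot-\mathbf a)$. We claim that
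\begin{equation}\label{eq:transl}
|f^{\mathbf a}|_k\lesssim\nm f_k,\qquad|f-f^{\mathbf a}|_{k-1}\lesssim\lambda^{-8}\nm f_k\qquad(1\le k\le L).
\end{equation}
The first bound is trivial for $k=0$. Suppose it holds for $k-1$. Then the second bound for $k$ follows from $f-f^{\mathbf a}=\int_0^1\mathbf a\cdot(\partial f)^{s\mathbf a}\,ds$. Taking $f=u$ gives $|u-u^{\mathbf a}|_{k-1}\lesssim\lambda^{-7}\le\omega/\lambda$. By the pointwise form of Fact \ref{f:calc}(4), we may therefore compute $|f^{\mathbf a}|_k$ with $u^{\mathbf a}$ in place of $u$. What we then obtain is just a translate of $|f|_k$. This proves \eqref{eq:transl}.

\emph{Mollification.} Average \eqref{eq:transl} against the mollifier and its derivatives, and sum over the charts. We get the first assertion of the fact, together with
\begin{equation}\label{eq:moll}
\nm{\partial^jPf}_L\lesssim\ell^{-j}\nm f_L,\qquad\nm{\partial^j\nabla\tu}_L\lesssim\ell^{-j}\omega\qquad(0\le j\le K).
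\end{equation}
For the second bound we let one spatial derivative fall on $u$, and use $\nm u_L+\nm{\nabla u}_L\lesssim\omega$. Since $\nm{u-\tu}_{L-1}\lesssim\omega/\lambda$, the bounds \eqref{eq:moll} also hold with the left sides taken in the gauge $(\tu,\lambda,\omega)$.

\emph{Long words.} Let $W$ be a word of length $j\le K$ in that gauge. Then $WPf$ is a sum, with bounded coefficients, of terms
\[
\partial^{j_0}Pf*\partial^{j_1}(\tu/\omega)*\dots*\partial^{j_p}(\tu/\omega),\qquad j_0+\dots+j_p\le j.
\]
By \eqref{eq:moll}, $\nm{WPf}_L\lesssim\ell^{-j}\nm f_L$. Thus all words of length between $L$ and $L+K$, applied to $Pf$, are $O(\ell^{-K}\nm f_L)$. When both frequencies are multiplied by $\Gamma$, each such word gains a factor of at most $\Gamma^{-L}\le\ell^K$. Shorter words are already covered by \eqref{eq:moll}. The same argument applies to $\nabla\tu$.
\end{proof}

\section{Oscillating profiles}\label{sec:prof}

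\begin{proof}[Proof of Fact \ref{f:prof}]
Put $\zeta=\nabla\psi$, and let $\hat F$ be the primitive of $F$ in $\theta$ with mean zero. All the operations below are linear and local in $(t,x)$, with coefficients independent of $\theta$. They therefore preserve supports and zero means.

\begin{enumerate}
\item Let $\Omega=(\kappa'|\zeta|^2)^{-1}(\zeta\otimes\hat F-\hat F\otimes\zeta)$. By \eqref{eq:chain}, $\Div(\Omega[\phi])=(F+\Div\Omega)[\phi]$. The divergence of an antisymmetric $2$-tensor is divergence-free on every Riemannian manifold. Take $F^\circ=\Div\Omega$.

\item Let
\[
\Sigma=\frac1{\kappa'}\Big(\frac{\zeta\odot\hat F}{|\zeta|^2}-\frac{\ip{\hat F,\zeta}}{|\zeta|^4}\,\zeta\otimes\zeta\Big).
\]
Then $F[\phi]=\Div(\Sigma[\phi])-(\Div\Sigma)[\phi]$. The profile $\Div\Sigma$ has size $A\kappa/\kappa'\le A/\Gamma$ and order $k-1$. Repeat the argument on the remainder, $N$ times in all, and add the results.

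\item The same iteration, with the vector $(\kappa'|\zeta|^2)^{-1}\hat F\zeta$ in place of $\Sigma$, writes $F[\phi]$ as a divergence plus $O(\Gamma^{-N}A)$. This gives the first bound. For the second, apply the first to
\[
\frac d{dt}\int_MF[\phi]=\int_M(\mu'\partial_\theta F+D_uF+F\Div u)[\phi].
\]

\item Write $\hat F=\hat F^\perp+f\zeta$ with $\hat F^\perp\perp\zeta$. Put $X_0=-\hat F^\perp/\mu'$ and $\Pi=-f/\kappa'$. Let $X=X_0+X_0^\circ$, with $X_0^\circ$ from (1). Then $X[\phi]$ is divergence-free, and $\mu'\partial_\theta X_0+\kappa'\zeta\,\partial_\theta\Pi=-F$. By \eqref{eq:chain},
\[
\mathcal L_u(X[\phi])+\nabla(\Pi[\phi])+F[\phi]=\big(\mu'\partial_\theta X_0^\circ+\nabla\Pi+D_uX+\nabla_Xu+(\Div u)X\big)[\phi].
\]
The profile on the right has size $A(\kappa/\kappa'+\mu/\mu')\lesssim A/\Gamma$ and order $k-2$. Repeat the argument with it in place of $F$, $N$ times in all, and add the results.\qedhere
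\end{enumerate}
\end{proof}

\section{The symmetric divergence}\label{sec:div}

\begin{blackbox}[Traction problem]\label{bb:traction}
There is a linear map $\mathcal S$, from the $L^2$ vector fields orthogonal to $\kk$ to the symmetric $2$-tensors of class $H^1$, such that
\[
\Div\mathcal SF=F,\qquad(\mathcal SF)\nu=0\text{ on }\partial M,\qquad\nm{\mathcal SF}_{H^{k+1}}\lesssim\nm F_{H^k}\quad(k\ge0).
\]
If $F=0$ on $M_{<2d}$, then $\nm{\mathcal SF}_{C^k(M_{<d})}\lesssim_{k,d}\nm F_{L^2}$ for every $k$.
\end{blackbox}

\begin{rem}
Here $\mathcal SF$ is the symmetric gradient of a vector field. Existence follows from Korn's inequality and the Lax--Milgram lemma, and the estimates are global and local elliptic regularity. See \cite[Chapter 5, Sections 11--12]{Ta}.
\end{rem}

\begin{proof}[Proof of Fact \ref{f:div}]
If $\partial M=\emptyset$, take $\mathcal R=\mathcal S$. Otherwise let $s=\mathrm{dist}(\cdot,\partial M)$, and choose $d$ so that $M_{<4d}$ is a geodesic collar.

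\emph{Solving in the collar.} If $f$ is a function and $X$ is tangent to the level sets of $s$, then
\[
\Div(f\,\partial_s\otimes\partial_s+\partial_s\odot X)=\big(\partial_sf+f\Div\partial_s+\Div X\big)\partial_s+\big(\nabla_{\partial_s}X+\nabla_X\partial_s+(\Div\partial_s)X\big).
\]
The second bracket is tangential, and $\Div X$ involves only tangential derivatives. So, given $F$, we can solve a linear ODE in $s$ for $X$, and then one for $f$, with zero data at $s=0$. This gives a symmetric tensor $\mathcal CF$ in the collar with $\Div\mathcal CF=F$. The map $\mathcal C$ loses at most one derivative. Moreover, $\mathcal CF$ vanishes on $\partial M$, and on any set $M_{<s'}$ on which $F$ vanishes.

Let $\chi_d(s)$ be a cutoff equal to $1$ for $s\le2d$ and to $0$ for $s\ge3d$. The field
\[
\mathcal TF=F-\Div(\chi_d\,\mathcal CF)
\]
is supported in $M_{\ge2d}$. It is orthogonal to $\kk$ if $F$ is.

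\emph{Data supported in $M_{\ge2d}$.} Let $\mathcal H$ be the space of $L^2$ fields supported in $M_{\ge2d}$ and orthogonal to $\kk$. Take $F\in\mathcal H$ and put $S=\mathcal SF$. For $0<r<d$, let $\psi_r(s)$ be a cutoff equal to $1$ for $s\le r/2$ and to $0$ for $s\ge r$, with $|\psi_r'|\lesssim1/r$. Put
\[
G=\Div(\psi_rS)=\psi_r'\,S\partial_s.
\]
Since $S\partial_s=0$ on $\partial M$, all tangential derivatives of $G$ are $O(\nm F_{L^2})$, uniformly in $r$. Also $G$ is supported in $\{r/2\le s\le r\}$. So all tangential derivatives of $\mathcal CG$ are $O(r\nm F_{L^2})$. For $s\ge r$ the ODEs are homogeneous, and the same bound follows there for all derivatives. Define
\[
\mathcal BF=(1-\psi_r)S+\chi_d\,\mathcal CG,\qquad\mathcal KF=\mathcal TG=-\chi_d'\,(\mathcal CG)\partial_s.
\]
Then $\mathcal BF$ is supported in $M_{\ge r/2}$, and
\[
\Div\mathcal BF=F-\mathcal KF,\qquad\nm{\mathcal KF}_{C^k(M)}\lesssim_kr\nm F_{L^2}.
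\]
In particular $\mathcal K$ maps $\mathcal H$ to itself. Fix $r$ so that its norm on $\mathcal H$ is at most $\frac12$. Then $(1-\mathcal K)^{-1}=1+\mathcal K(1-\mathcal K)^{-1}$ is bounded on $\mathcal H\cap H^k$ for every $k$, and $\mathcal B$ is bounded from $\mathcal H\cap H^k$ to $H^k$.

\emph{Conclusion.} Take $s_0=r/2$ and
\[
\mathcal R=\chi_d\,\mathcal C+\mathcal B(1-\mathcal K)^{-1}\mathcal T.
\]
Then $\Div\mathcal RF=(F-\mathcal TF)+\mathcal TF=F$. The boundary and support properties follow from those of $\mathcal C$ and $\mathcal B$. The estimate follows from Sobolev embedding.
\end{proof}

\section{Results related to the Euler equation}\label{sec:results}

Throughout this section $0<\beta<\frac13$. A smooth vector field is called \textbf{admissible} if it is divergence-free and tangent to $\partial M$.

\subsection{Prescribed energy}

\begin{proof}[Proof of Theorem \ref{thm:onsager}]
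Extend $e$ to a smooth nonnegative function on a larger interval $I$, vanishing at its ends. Put $\eta=e/(n\int_M\sigma)$. Then
\begin{equation}\label{eq:trivial}
(\bar V,\bar p,\bar R)=(0,\,-\eta\sigma,\,\eta\sigma g)
\end{equation}
is a strict subsolution with $\int_M\tr\bar R=e$. Apply Theorem \ref{thm:h}.
\end{proof}

\begin{cor}\label{cor:ball}
Let $B$ be a smooth closed ball in a Riemannian manifold of dimension at least two, and let $e\in C_c^\infty(\mathbb R)$ be nonnegative. There is a $C^\beta$ weak solution on that manifold, supported in $\supp e\times B$, with energy $e$.
\end{cor}

\begin{proof}
Use \eqref{eq:trivial} with $M=B$ and $I\supset\supp e$. The resulting $V$ and $p$ are continuous, and they vanish on $\partial B$ and whenever $e(t)=0$. Extend them by zero. Cutting off a test field at distance $r$ from $\partial B$ produces an error of size $O(\sup_{B_{<r}}(|V|^2+|p|))$, which tends to zero with $r$. So the extension is a weak solution.
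\end{proof}

\subsection{Momentum is the only obstruction}

\begin{lem}\label{lem:sub}
Let $\bar V$ be smooth on $I\times M$, admissible at each time, and with constant momenta. Suppose that $\partial_t\bar V+\Div(\bar V\otimes\bar V)$ is a gradient at both ends of $I$. Then $\bar V$ is the velocity of a strict subsolution.
\end{lem}

\begin{proof}
Choose a smooth $p_0$ such that $F=\partial_t\bar V+\Div(\bar V\otimes\bar V)+\nabla p_0$ vanishes at both ends of $I=[t_0,t_1]$. Since the momenta are constant, $F(t)$ is orthogonal to $\kk_N$.

On $\kk$, the functionals $X\mapsto\int_M\ip{\nabla f,X}=\int_{\partial M}f\ip{X,\nu}$, for $f\in C^\infty(M)$, have common kernel $\kk_N$. So finitely many of them form a basis of the annihilator of $\kk_N$. Add to $p_0$ a combination of the corresponding functions $f$, with coefficients linear in $F(t)$. In this way we make $F(t)$ orthogonal to all of $\kk$, and $F$ still vanishes at the ends of $I$.

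The tensor $\mathcal RF$ is smooth, and vanishes on $\partial M$ and at the ends of $I$. Hence $\mathcal RF=\eta\sigma h_0$ with $\eta=(t-t_0)(t_1-t)$ and $h_0$ smooth. For a large constant $C$, take $\bar R=\eta\sigma(Cg-h_0)$ and $\bar p=p_0-C\eta\sigma$.
\end{proof}

\begin{cor}\label{cor:closure}
Let $\bar V$ be smooth on $[0,T]\times M$ and admissible at each time. The following are equivalent.
\begin{enumerate}
\item The momenta of $\bar V$ are constant.
\item $\bar V$ is the weak-$*$ limit in $L^\infty$ of a sequence of $C^\beta$ weak solutions, each equal to $\bar V$ on $[0,T]\times\partial M$.
\end{enumerate}
\end{cor}

\begin{rem}
If $\kk_N=0$, as on a closed hyperbolic manifold, condition 1 is empty. Every smooth admissible motion is then such a limit, and its boundary values are attained exactly.
\end{rem}

\begin{proof}
Weak solutions have constant momenta, so 2 implies 1. Conversely, assume 1. The $L^2$ projection $X_0$ of $\bar V(t)$ onto $\kk_N$ is independent of $t$. It is a steady solution, since $\nabla_{X_0}X_0=-\frac12\nabla|X_0|^2$.

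Use Seeley's operator to extend $\bar V-X_0$ to a smooth field with compact support in time. This operator acts only in $t$, so it preserves admissibility and orthogonality to $\kk_N$. Now apply Lemma \ref{lem:sub} and Theorem \ref{thm:h} on a larger interval.
\end{proof}

\begin{cor}\label{cor:join}
Let $V_0$ and $V_1$ be admissible and $T>0$. There is a $C^\beta$ weak solution with $V(0)=V_0$ and $V(T)=V_1$ if and only if $V_0$ and $V_1$ have the same momenta.
\end{cor}

\begin{proof}
Necessity is clear. For sufficiency, let $W_i$ be the admissible part of $-\Div(V_i\otimes V_i)$ in the Helmholtz decomposition. Its momenta vanish. Let $f(t)$ be smooth, equal to $1$ near $0$ and to $0$ near $T$. Then
\[
\bar V=f\,(V_0+tW_0)+(1-f)(V_1+(t-T)W_1)
\]
satisfies the hypotheses of Lemma \ref{lem:sub} on $[0,T]$. Apply Theorem \ref{thm:h}.
\end{proof}

\subsection{Non-uniqueness with decreasing energy}

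\begin{cor}\label{cor:nonunique}
Let $(V^*,p^*)$ be a smooth solution of \eqref{eq:euler} on a neighbourhood of $[0,T]$, and let $\varepsilon>0$. There are infinitely many $C^\beta$ weak solutions on $[0,T]$ which have the same initial value and the same strictly decreasing energy, and which stay within $\varepsilon$ of $V^*$ in $L^2(M)$.
\end{cor}

\begin{proof}
On a slightly larger interval take the strict subsolution $(V^*,p^*-\eta\sigma,\eta\sigma g)$. Choose $\eta$ small, and positive and strictly decreasing on $[0,T]$. The solutions produced by the iteration have the strictly decreasing energy $\nm{V^*}_{L^2}^2+n\eta\int_M\sigma$. By weak convergence, $\nm{V-V^*}_{L^2}^2$ tends to $n\eta\int_M\sigma$ as $\lambda_0\to\infty$, uniformly in $t$.

Fix a large $\lambda_0$. For $j\ge0$, let $V^{(j)}$ be the result of the iteration with one change: at step $q=j$, we replace $b_c$ by $-b_c$ on all the intervals with $k\tau\ge T/2$. This affects none of the estimates.

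The new state at time $t$ depends only on the old state at times within $O(l)$ of $t$, where $l=\Gamma_q^{-3}\delta_{q+1}\ge\tau$. These lengths have a small sum when $\lambda_0$ is large. Hence all the $V^{(j)}$ agree on $[0,T/4]$.

Let $j<j'$. The two iterations agree up to level $j$. At the next step, at time $T$, they have the same $v$ and opposite $w$. By \eqref{eq:tele}, \eqref{eq:ww} and Fact \ref{f:prof}(3),
\[
\nm{w(T)}_{L^2}^2=\int_M\tr Q(T)+O(\delta_{j+1})\gtrsim\delta_j.
\]
The correction $z$ and all later increments are $O(\delta_{j+1}^{1/2})$ in total. Therefore $V^{(j)}(T)\ne V^{(j')}(T)$.
\end{proof}

\end{document}
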